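\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Ot}{\widetilde{O}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\Cost}{\mathtt{Cost}}
\newcommand{\Last}{\mathtt{Last}}
\newcommand{\Con}{\mathtt{Con}}
\newcommand{\rev}{\mathtt{rev}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cS}{\mathcal{S}}

\begin{document}

\title{Near-Optimal Fault-Tolerant Exact Distance Labels}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A \emph{fault-tolerant distance labeling} gives a label to each vertex and edge of a graph $G$, so that the distance from $s$ to $t$ after the failure of a set $F$ can be computed from the labels of $s$, $t$ and the members of $F$. This paper studies the length of such labels when the distance must be \emph{exact} and $|F|\le f$. The best previous bound for $n$-vertex graphs, due to Bodwin and Parter, is $O(n^{2-1/2^{f-1}}\log n)$ bits. It applies to edge failures in unweighted undirected graphs.

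We show that for every fixed $f$, labels of $n\cdot\mathrm{polylog}(n)$ words suffice, even for vertex and edge failures in weighted directed graphs. This is optimal up to the polylogarithmic factor, since $\Omega(n)$ bits are needed without failures. The label of a vertex is a sparse subgraph of $G$, and the subgraphs held by the source and by the failed elements together contain a shortest-path tree of the surviving graph.

For weighted directed \emph{planar} graphs we obtain labels of $n^{2/3}\cdot\mathrm{polylog}(n)$ words for every fixed $f$. This answers a question of Bar-Natan, Charalampopoulos, Gawrychowski, Mozes and Weimann, who handled one failure and asked whether nontrivial labels exist for more.

Both constructions are deterministic and run in polynomial time. They follow from one theorem on the \emph{last edges} of replacement paths: given a target, every vertex can be assigned polylogarithmically many edges entering it, so that the last edge needed after a failure is always held by the source or by a failed element.
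\end{abstract}

\section{Introduction}

\paragraph{Background and motivation}
A distance labeling distributes the metric of a network among its vertices, so that any two of them can find their distance from their own labels. For general unweighted $n$-vertex graphs the optimal label length is $\Theta(n)$ bits \cite{GPPR04}. Once some links or nodes fail, however, the stored distances may be wrong. Courcelle and Twigg \cite{CT07} therefore studied \emph{fault-tolerant} (or \emph{forbidden-set}) labels. Here the decoder also receives the labels of the failed elements, and must report the distance in the surviving network. Writing the whole graph into each label is a solution of quadratic length. The question is whether exact distances under several failures force the length towards this trivial bound, or whether it can stay close to linear.

Our starting point is the work of Parter and Peleg \cite{PP13} on fault-tolerant BFS trees. Call a shortest path in the surviving graph a \emph{replacement path}. Their key observation is that a subgraph preserving the distances from a source is described by the \emph{last edges} of replacement paths, and hence can be analyzed one target at a time. For one failure in an unweighted graph, an exchange argument on unique shortest paths then shows that each target needs $O(\sqrt n)$ last edges. This approach was extended to more failures in \cite{P15,BGPV17}, and the best known exact labels \cite{BP23} store the resulting subgraph at its source.

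Labels of this kind cannot be short. Against $f$ failures, such a subgraph may need $\Omega(n^{2-1/(f+1)})$ edges \cite{P15}, and with weights a single failure may force $\Omega(n^2)$ edges \cite{DTCR08}. Yet in the lower bound graph of \cite{PP13}, each failure calls for only one new edge per target, and that edge could be stored at the place of the failure. We therefore keep the reduction to last edges, but ask \emph{who should store} each last edge, instead of how many there are. With several failures, the right edge depends on the source and on all the failures jointly, while each of them must prepare its label without knowing the others. We prove that one of them can nevertheless always predict the edge, up to polylogarithmically many guesses.

\paragraph{Contributions}
Except in Sec.~\ref{sec:many}, $f$ is an arbitrary constant, and $\Ot(\cdot)$ hides a factor $O(\log^{C}n)$, where $C$ and the implicit constant depend only on $f$. Sec.~\ref{sec:prelim} defines the labeling problem and a combinatorial counterpart, the \emph{local structure}, in which every label is a subgraph. Sec.~\ref{sec:lower} recalls the known limits on labels and shows that local structures need $\Omega(n\log n)$ edges per subgraph.

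Our main result (Thm.~\ref{thm:general}) is that every weighted directed graph has a local structure with $\Ot(n)$ edges per subgraph, and hence exact labels of $\Ot(n)$ words, for $f$ vertex or edge failures. For planar graphs the length drops to $\Ot(n^{2/3})$ words (Thm.~\ref{thm:planar}). The table compares these bounds with earlier ones, omitting polylogarithmic factors.

\begin{center}
\begin{tabular}{llll}
\hline
Graphs & Failures & Previous & This paper\\
\hline
unweighted, undirected & $f\ge2$ edges & $n^{2-1/2^{f-1}}$ \cite{BP23} & $n$\\
weighted, directed & $f\ge 2$ vertices or edges & $n^2$ (trivial) & $n$\\
weighted, directed, planar & $f\ge2$ vertices or edges & $n$ (trivial) & $n^{2/3}$\\
\hline
\end{tabular}
\end{center}

Both results are derived in Sec.~\ref{sec:upper} from a theorem on short lists of last edges (Thm.~\ref{thm:lists}), which is proved in Sec.~\ref{sec:lists}. The exponent $C$ given by that proof grows very quickly with $f$. For \emph{unweighted} graphs, Sec.~\ref{sec:many} adds a short algebraic scheme, based on the technique of \cite{BS19,KS23}, that uses $O(fn\log n)$ bits for every $f$. That scheme reports distances only, and not paths.

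\paragraph{Related work}
The closest result for general graphs is by Bodwin and Parter \cite{BP23}. Their labels for $f$ edge failures in unweighted undirected graphs have $O(n^{2-1/2^{f-1}}\log n)$ bits, which is near-optimal for $f=1$. The recent paper \cite{HLRS26} cites their scheme as the best known for exact distances. Their decoder needs only the names of the failed edges. Ours reads their labels, as the standard model permits, and in weighted graphs this is unavoidable (Obs.~\ref{obs:known}).

Courcelle and Twigg \cite{CT07} gave exact labels of $O(\tau^2\log^2 n)$ bits for graphs of treewidth $\tau$. For planar graphs this is no better than storing the graph. Bar-Natan et al.\ \cite{BCGMW22} achieved $O(n^{2/3})$ words for one vertex failure in weighted directed planar graphs, and named nontrivial labels for more than one failure as a main open question. Thm.~\ref{thm:planar} resolves it. Their second question, whether $n^{2/3}$ can be lowered towards the failure-free bound of about $\sqrt n$, remains open. Much shorter labels are known for \emph{approximate} distances in undirected graphs, both planar \cite{ACG12} and general \cite{DP21,HLRS26,L26}.

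The centralized version of the problem concerns \emph{distance sensitivity oracles}. Exact oracles are known for one or two failures in weighted directed graphs \cite{DTCR08,DP09}, for many edge failures in undirected graphs \cite{DR22,DG24}, and, by algebraic methods, for many failures in graphs with small integer weights \cite{BS19,KS23}. An oracle may probe any part of its memory, and Bodwin and Parter \cite{BP23} note that it is unclear how to divide such a structure into labels.

Our proof takes from \cite{PP13} the reduction to last edges and the use of uniqueness in exchange arguments. Flows were used to select incoming edges for fault-tolerant reachability by Baswana, Choudhary and Roditty \cite{BCR16}. Cheapest disjoint paths between one root and all other vertices were studied through residual graphs by Suurballe and Tarjan \cite{ST84} and by Bil\`o et al.\ \cite{BDGLPR21}. We also use the heavy path decomposition of Sleator and Tarjan \cite{ST83}. The new ingredient is the decomposition of augmenting paths in Sec.~\ref{sec:lists}.

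\section{Preliminaries}
\label{sec:prelim}

\paragraph{Notation}
Let $G=(V,E)$ be a simple directed graph on $n$ vertices with edge weights in $\{1,\dots,W\}$. A \emph{word} has $O(\log(nW))$ bits. An undirected edge is treated as two opposite directed edges, which at most doubles $f$. A \emph{fault set} is a set $F\subseteq V\cup E$ with $|F|\le f$. We write $V(F)$ for the failed vertices together with the endpoints of the failed edges, and $\dist(s,t,G\setminus F)$ for the distance from $s$ to $t$ once $F$ is removed. The subpath of $P$ from $x$ to $y$ is $P[x,y]$, and $\circ$ denotes concatenation. If a set $X(u)$ is defined for each vertex $u$, then $X(U)$ stands for $\bigcup_{u\in U}X(u)$.

\begin{definition}
An \emph{$f$-FT distance labeling scheme} assigns a label to every vertex and edge of $G$. For every fault set $F$ and all $s,t\in V\setminus F$, a decoder with no access to $G$ must compute $\dist(s,t,G\setminus F)$ from the labels of $s$, $t$ and the members of $F$.
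\end{definition}

\begin{definition}
An \emph{$f$-FT local structure} assigns a subgraph $H(x)\subseteq G$ to every vertex $x$, so that for every fault set $F$ and all $s,t\in V\setminus F$,
\[
\dist\bigl(s,t,\,H(\{s\}\cup V(F))\setminus F\bigr)=\dist(s,t,G\setminus F).
\]
Its \emph{size} is the largest number of edges in any $H(x)$.
\end{definition}

\section{Lower Bounds}
\label{sec:lower}

Two known facts set the scale for our results. The first is from \cite{GPPR04}, and the second is a form of the dual-failure lower bound of \cite{BGPV17}.

\begin{observation}
\label{obs:known}
(a) Some label must have $\Omega(n)$ bits, even for $f=0$ and unit weights.\\
(b) If the decoder receives only the names of the failed elements, then for $f=2$ and $W=O(n)$ some label must have $\Omega(n^2)$ bits.
\end{observation}

\begin{proof}
For (a), the $n$ vertex labels determine the graph. For (b), take two directed paths $[s=a_1,\dots,a_d]$ and $[b_d,\dots,b_1=t]$ with unit weights. Add any subset of the edges $(a_i,b_j)$, $i,j<d$, with weights $2(2d+1-i-j)$. The $s$--$t$ path through $(a_i,b_j)$ has length $4d-i-j$. After $a_{i+1}$ and $b_{j+1}$ fail, the distance equals this value exactly when that edge is present. So the labels of $s$ and $t$ determine $(d-1)^2$ arbitrary bits.
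\end{proof}

For local structures, a logarithmic loss is necessary already for one failure.

\begin{theorem}
For every $n=2^{h+1}$ there is a weighted directed $n$-vertex graph on which every $1$-FT local structure has size $\Omega(n\log n)$.
\end{theorem}

\begin{proof}
As in \cite{PP13}, we attach a path to a complete bipartite graph. Let $d=2^h$. Take a directed path $[p_1,\dots,p_d]$ with unit weights, and a set $X$ of $d$ further vertices. For $1\le i<d$, let $2^{\ell(i)}$ be the largest power of two dividing $i$, and join $p_i$ to every $x\in X$ by an edge of weight $(h-\ell(i))d$.

Fix $i$, $x$ and $0\le q<2^{\ell(i)}$. Let the source be $p_{i-q}$, and let $p_{i+q+1}$ fail. Every other reachable path vertex $p_{i'}$, $i'\neq i$, has $\ell(i')<\ell(i)$. Since $q<d$, the only shortest path to $x$ ends with $(p_i,x)$. This edge therefore lies in $H(p_{i-q})$ or in $H(p_{i+q+1})$. These pairs are disjoint for different $q$, so the edge lies in at least $2^{\ell(i)}$ of $H(p_1),\dots,H(p_d)$. For each $0\le\ell<h$ there are $2^{h-1-\ell}$ indices with $\ell(i)=\ell$. The $d$ subgraphs thus have at least $hd^2/2$ edges in total, and one of them has at least $hd/2$.
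\end{proof}

\section{Upper Bounds}
\label{sec:upper}

Both labeling schemes of this section rest on the next theorem, whose proof occupies Sec.~\ref{sec:lists}.

\begin{theorem}
\label{thm:lists}
Fix $f$. Given $G$ and a target $v$, one can compute in deterministic polynomial time a list $\Last_v(x)$ of $\Ot(1)$ edges entering $v$ for every $x\in V$, with the following property. If $F$ is a fault set and $v$ is reachable from $s\ne v$ in $G\setminus F$, then some shortest $s$--$v$ path in $G\setminus F$ ends with an edge of $\Last_v(\{s\}\cup V(F))$.
\end{theorem}

\subsection{General Graphs}

\begin{theorem}
\label{thm:general}
For every fixed $f$, every weighted directed $n$-vertex graph has an $f$-FT local structure of size $\Ot(n)$ and $f$-FT distance labels of $\Ot(n)$ words. Both are computable in deterministic polynomial time. From the labels of $s$ and $F$, the decoder obtains a shortest-path tree from $s$ in $G\setminus F$ using $\Ot(n)$ word operations.
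\end{theorem}

\paragraph{The Algorithm}
Compute the lists of Thm.~\ref{thm:lists} for every target, and set
\[
H(x)=\bigcup_{v\in V}\Last_v(x).
\]
The label of a vertex $x$ consists of its name and of $H(x)$ with its weights. The label of an edge consists of the labels of its endpoints. The decoder forms $H=H(\{s\}\cup V(F))$ and runs Dijkstra's algorithm from $s$ in $H\setminus F$.

\paragraph{Analysis}
Each $H(x)$ has $\Ot(n)$ edges, which gives the bounds on length and time. As $H\subseteq G$, no distance is underestimated. We show that $\dist(s,v,H\setminus F)\le\dist(s,v,G\setminus F)$ by induction on the right-hand side, when it is finite. This is clear for $v=s$. Otherwise some shortest $s$--$v$ path in $G\setminus F$ ends with an edge $(u,v)$ of $H$, and this edge survives in $H\setminus F$. Weights are positive, so the induction hypothesis applies to $u$, and the claim for $v$ follows. This proves Thm.~\ref{thm:general}.\qed

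\subsection{Planar Graphs}

\begin{theorem}
\label{thm:planar}
For every fixed $f$, every weighted directed planar $n$-vertex graph has $f$-FT distance labels of $\Ot(n^{2/3})$ words. They are computable in deterministic polynomial time and can be decoded using $\Ot(n^{2/3})$ word operations.
\end{theorem}

We use \emph{$r$-divisions} \cite{F87,KMS13}. The edges of a planar graph can be partitioned, in polynomial time, into $O(n/r)$ \emph{regions} of $O(r)$ edges each, so that each region $R$ has a set $\partial R$ of $O(\sqrt r)$ boundary vertices. Here a vertex is a \emph{boundary} vertex if it lies in more than one region. The other vertices of a region are \emph{interior}. We take $r=\lceil n^{2/3}\rceil$ and ignore isolated vertices. No other property of planar graphs is used.

\paragraph{The Algorithm}
For distinct $u,v\in\partial R$, let $\delta_R(u,v)$ be the length of a shortest $u$--$v$ path in $R$ whose internal vertices are all interior. If it is finite, call the triple $(u,v,R)$ a \emph{shortcut} of that length. For each region $R$ and each $v\in\partial R$ separately, add to $G$ a new vertex $g$, with an edge $(u,g)$ of weight $\delta_R(u,v)$ for each shortcut $(u,v,R)$. Apply Thm.~\ref{thm:lists} with target $g$. This assigns to every $x\in V$ a list of $\Ot(1)$ shortcuts for the pair $(R,v)$.

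The label of a vertex holds its name and all its shortcuts with their lengths. An interior vertex also stores its region. The label of an edge holds its region and the labels of its endpoints. There are $O(n/\sqrt r)$ pairs $(R,v)$, so a label has $\Ot(n/\sqrt r+r)=\Ot(n^{2/3})$ words.

Given a query, call a region \emph{touched} if it contains a failed edge, or if $s$, $t$ or a failed vertex is interior to it. The decoder knows all the touched regions. It forms a graph $\widehat G$ from these regions and from the stored shortcuts of untouched regions, deletes $F$, and returns $\dist(s,t,\widehat G)$. Deleting a failed vertex also deletes the shortcuts that start or end at it.

\paragraph{Analysis}
A shortcut of an untouched region whose endpoints survive represents a path in $G\setminus F$. Hence no distance is underestimated. Call a vertex \emph{relevant} if it is a boundary vertex or lies in a touched region. Since $t$ is relevant, Thm.~\ref{thm:planar} follows from the next lemma.

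\begin{lemma}
Every relevant vertex $v$ reachable from $s$ in $G\setminus F$ has $\dist(s,v,\widehat G)\le\dist(s,v,G\setminus F)$.
\end{lemma}

\begin{proof}
Write $d(u)=\dist(s,u,G\setminus F)$ and use induction on $d(v)$. Let $v\neq s$, let $P$ be a shortest $s$--$v$ path in $G\setminus F$, and let $R$ be the region of its last edge. If $R$ is touched, then this edge is in $\widehat G$ and its tail is relevant, so the induction hypothesis completes the step.

Suppose that $R$ is untouched. Then $v\in\partial R$, because $v$ is relevant. Also $s$ is not interior to $R$. Walking backwards along $P$ from $v$, we therefore stay in $R$ until we meet another vertex $u\in\partial R$, and so $d(u)+\delta_R(u,v)\le d(v)$. By Thm.~\ref{thm:lists}, the labels contain a shortcut $(u^*,v,R)$ that minimizes $d(u^*)+\delta_R(u^*,v)$. This sum is at most $d(v)$. Thus $u^*$ is a surviving boundary vertex with $d(u^*)<d(v)$, and the shortcut is in $\widehat G$. Apply the induction hypothesis to $u^*$.
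\end{proof}

\section{Short Lists of Last Edges}
\label{sec:lists}

We now prove Thm.~\ref{thm:lists}. The first step turns the source and the failures into $f+1$ sources of a minimum-cost flow. The advantage is that a source of flow can be moved along an augmenting path, with a fully known effect on the optimum. Using such moves, we show that every augmenting path consists of $O(1)$ pieces, each taken from a short catalog of a single source.

\subsection{From Failures to Flows}

\paragraph{The network}
Fix the target $v$ and let $k=f+1$. Build a network $N$ as follows. Delete the edges leaving $v$, and call $v$ the \emph{root} $\rho$. Replace every other vertex $x$ by two nodes joined by an arc $(x^-,x^+)$ of weight zero. Replace every edge $(x,y)$ by the arc $(x^+,y^-)$ of the same weight, where $v^-=\rho$. From each node other than $\rho$, add $k$ parallel \emph{spare} arcs to $\rho$, each heavier than all the non-spare arcs together. Finally, break ties as in \cite{PP13}: if the arcs are $e_1,\dots,e_m$, with weights $w(e_i)$, put $\Cost(e_i)=2^{m+1}w(e_i)+2^i$. Costs are then positive, and every nonzero vector in $\{0,\pm1\}^m$ has nonzero cost.

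A \emph{dart} is an arc together with a direction of traversal, forward or backward. In this section, a \emph{path} is a sequence of consecutive darts that repeats no node. A \emph{trivial} path is a single node. The reversal of $P$ is $\rev(P)$. The \emph{vector} of a path has $+1$ on its forward arcs and $-1$ on its backward arcs, and the cost of the path is the cost of this vector. A path is determined by its first node and its vector, and we use the same symbol for a path and its vector.

Let $T$ be a multiset of at most $k$ nodes. Copies of a node count as distinct \emph{members} of $T$, and $T+x$ and $T-x$ denote the addition and removal of one member. A \emph{$T$-flow} is a vector in $\{0,1\}^m$ whose net outflow at every node $u\ne\rho$ is the multiplicity of $u$ in $T$. Copies of $\rho$ are allowed in $T$ and have no effect. The spare arcs ensure that a $T$-flow exists. The cheapest one is unique, and we denote it by $\varphi(T)$.

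The failure of a vertex $x\neq v$ is the failure of the arc $(x^-,x^+)$, so we may regard $F$ as a set of at most $f$ arcs.

\begin{lemma}
\label{lem:flow}
Let $P$ be the cheapest directed $s^-$--$\rho$ path in $N\setminus F$. Let $T$ consist of $s^-$ and of the tail of each arc of $F$. Then $\varphi(T)$ uses the last arc of $P$.
\end{lemma}

\begin{proof}
View $\varphi(T)-P$ as a set of darts. Its net outflow at a node $u\neq\rho$ is the number of failed arcs with tail $u$. Failed arcs occur in it only as forward darts. After deleting these darts we are left with a set $D$ whose net outflow is nonnegative at every $u\ne\rho$.

If $\varphi(T)$ misses the last arc of $P$, then $D$ has a dart leaving $\rho$. A trail in $D$ that starts with this dart cannot get stuck before returning to $\rho$, so $D$ contains a directed cycle $C$. The vector $\varphi(T)-C$ is another $T$-flow, and hence $\Cost(C)<0$. But $P+C$ is an $\{s^-\}$-flow avoiding $F$. It contains a directed $s^-$--$\rho$ path, and hence $\Cost(C)\ge0$. This is a contradiction.
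\end{proof}

\paragraph{Augmenting paths}
The \emph{residual network} $N_T$ contains the backward dart of each arc used by $\varphi(T)$ and the forward dart of every other arc. Every cycle in $N_T$ has positive cost, since adding it to $\varphi(T)$ gives another $T$-flow. Two distinct paths of $N_T$ with the same endpoints differ by a nonzero vector in $\{0,\pm1\}^m$. So shortest paths in $N_T$ are unique, and their subpaths are shortest as well.

For $|Z|<k$, let $Q(x\mid Z)$ be the shortest $x$--$\rho$ path in $N_Z$. We call it an \emph{augmenting path of order} $|Z|+1$.

\begin{observation}
\label{obs:trees}
(a) $\varphi(Z+x)=\varphi(Z)+Q(x\mid Z)$.\\
(b) For fixed $Z$, the paths $Q(x\mid Z)$ form a tree directed towards $\rho$. In particular, the suffix of $Q(x\mid Z)$ starting at a node $c$ is $Q(c\mid Z)$.\\
(c) For fixed $T$, the paths $Q(x\mid T-x)$, $x\in T$, also form a tree directed towards $\rho$.
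\end{observation}

\begin{proof}
The vector $\varphi(Z+x)-\varphi(Z)$ decomposes into an $x$--$\rho$ path and cycles of $N_Z$. So $Q(x\mid Z)$ exists and costs at most as much as this vector. Since $\varphi(Z)+Q(x\mid Z)$ is a $(Z+x)$-flow, (a) follows. Part (b) is the uniqueness of shortest paths.

For (c), part (a) shows that $\rev(Q(x\mid T-x))$ is a $\rho$--$x$ path in $N_T$ whose addition to $\varphi(T)$ gives $\varphi(T-x)$. Adding any $\rho$--$x$ path of $N_T$ to $\varphi(T)$ gives a $(T-x)$-flow, so this one is the shortest. The shortest paths from $\rho$ in $N_T$ form a tree.
\end{proof}

The \emph{connector} $\Con(x,y\mid Z)$, also of order $|Z|+1$, is the path from $x$ to $y$ in the tree of part (b). It follows $Q(x\mid Z)$ up to its first node on $Q(y\mid Z)$, and then follows $Q(y\mid Z)$ backwards to $y$. Its prefix ending at a node $c$ is $\Con(x,c\mid Z)$. By part (a),
\begin{equation}
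\label{eq:con}
\Con(x,y\mid Z)=\varphi(Z+x)-\varphi(Z+y).
\end{equation}
The induction below is possible because the tree of part (c) joins the members of $T$ by connectors of a \emph{lower} order.

\begin{observation}
\label{obs:con}
Let $x,y$ be distinct members of $T$. The $x$--$y$ path in the tree of Obs.~\ref{obs:trees}(c) is $\Con(x,y\mid T-x-y)$.
\end{observation}

\begin{proof}
Its vector is $Q(x\mid T-x)-Q(y\mid T-y)=\varphi(T-y)-\varphi(T-x)$. Compare with Eq.~(\ref{eq:con}).
\end{proof}

The next lemma says that any node between two sources can take the place of one of them.

\begin{lemma}
\label{lem:exchange}
Let $|T|=j+1\le k$. Let $y,y'$ be distinct members of $T$, let $x$ be any member, and let $c$ be a node of $\Con(y,y'\mid T-y-y')$. Then one of $y,y'$ can be replaced by $c$ so that the resulting multiset $T'$ has a member $x'$ with
\[
Q(x\mid T-x)=P\circ Q(x'\mid T'-x').
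\]
Here $P$ is trivial, or $P=\Con(x,c\mid Z)$ for some $Z\subset T$ with $|Z|=j-1$.
\end{lemma}

\begin{proof}
Write $Q_u=Q(u\mid T-u)$ for $u\in T$, and consider the tree formed by these paths. By Obs.~\ref{obs:con}, $c$ lies on its $y$--$y'$ path, so it lies on $Q_y$ or on $Q_{y'}$. By symmetry assume the former, and let $T'=T-y+c$. By Obs.~\ref{obs:trees}(b), $Q_y[c,\rho]=Q(c\mid T-y)=Q(c\mid T'-c)$.

\emph{Case 1: $c$ lies on $Q_x$.} Then $Q_x[c,\rho]=Q_y[c,\rho]$, and we take $x'=c$ and $P=Q_x[x,c]$. In a tree, the $y$--$y'$ path is contained in the union of the $x$--$y$ and $x$--$y'$ paths. Hence $P$ is a prefix of the $x$--$u$ path for some $u\in\{y,y'\}$. If $P$ is nontrivial then $u\ne x$, and Obs.~\ref{obs:con} gives $P=\Con(x,c\mid T-x-u)$.

\emph{Case 2: $c$ does not lie on $Q_x$.} Then $x\neq y$, and $Q_y[y,c]$ is a prefix of the $y$--$x$ path of the tree. With $Z=T-x-y$, Obs.~\ref{obs:con} gives
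\[
Q_y[y,c]=\Con(y,c\mid Z)=\varphi(Z+y)-\varphi(Z+c).
\]
On the other hand, $Q_y[y,c]=Q(y\mid T-y)-Q(c\mid T-y)=\varphi(T)-\varphi(T')$. Together these give $\varphi(T)-\varphi(Z+y)=\varphi(T')-\varphi(Z+c)$, that is, $Q(x\mid T-x)=Q(x\mid T'-x)$. Take $x'=x$ and let $P$ be trivial.
\end{proof}

\subsection{Catalogs of Paths}

A \emph{catalog} assigns to every node a set of $\Ot(1)$ paths of $N$. These paths need not pass through that node. All implicit constants and exponents depend only on $k$. For $1\le j\le k$, consider the following statements.
\begin{description}
\item[$(A_j)$] There is a catalog $\cA_j$ such that every augmenting path $Q(x\mid Z)$ of order $j$ is a concatenation of $O(1)$ paths from $\cA_j(Z+x)$.
\item[$(B_j)$] There is a catalog $\cB_j$ such that every connector $\Con(x,y\mid Z)$ of order $j$ is a concatenation of $O(1)$ paths from $\cB_j(Z+x+y)$.
\end{description}
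The paths in such a concatenation are its \emph{pieces}. We take pieces to be nontrivial, and a trivial path has none.

Statement $(A_1)$ holds with $\cA_1(x)=\{Q(x\mid\emptyset)\}$. We prove that $(A_j)$ implies $(B_j)$, and that $(B_j)$ implies $(A_{j+1})$ for $j<k$. The difficulty in the first implication is that a connector turns where two augmenting paths merge. This may happen in the middle of two pieces held by different nodes. To locate the turn, we first cut all augmenting paths into standard parts, few of which share any one dart.

\begin{lemma}
\label{lem:blocks}
Assume $(A_j)$. There are a family of nontrivial paths, called \emph{blocks}, and a bound $b=\Ot(1)$ such that\\
(a) every dart lies in $\Ot(1)$ blocks, and\\
(b) every subpath of an augmenting path of order $j$ is a concatenation of at most $b$ blocks.
\end{lemma}

\begin{proof}
Let $p=O(1)$ bound the number of pieces in $(A_j)$. For a node $c$, let $\cS(c)$ be the set of nontrivial paths that start at $c$ and are concatenations of at most $p$ paths from $\cA_j(c)$. Then $|\cS(c)|=\Ot(1)$. Let $\cS$ be the union of these sets.

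For $L\in\cS$, let $L^-$ be $L$ without its first dart, and let $c'$ be the first node of $L^-$. If $\cS(c')\neq\emptyset$, draw a \emph{pointer} from $L$ to a member of $\cS(c')$ whose common prefix with $L^-$ is longest. At most one pointer leaves each element. Deleting one pointer from every cycle of pointers therefore leaves a rooted forest on the $\Ot(n)$ elements of $\cS$.

Partition this forest into heavy paths, by joining each non-leaf to a child with the largest subtree. An upward path meets $O(\log n)$ heavy paths, since the subtree size at least doubles whenever it changes heavy path. Over each heavy path build a balanced binary tree, whose nodes define \emph{intervals} of that path. Every element of $\cS$ lies in $O(\log n)$ intervals, and the elements of any upward path can be partitioned into $O(\log^2n)$ intervals.

A sequence of elements that follows the pointers \emph{spells} a walk in $N$, namely the sequence of their first darts. The blocks are all single darts, together with those walks spelled by intervals that are paths. A dart leaving $c$ is the first dart of at most $|\cS(c)|$ elements. This proves (a).

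For (b), consider a subpath of an augmenting path $Q=Q(x\mid Z)$ of order $j$. \emph{Mark} $\rho$ and the endpoints of all paths in $\cA_j(Z)$. There are $\Ot(1)$ marked nodes, and we cut the subpath at those it contains. It remains to handle a segment $[c_0,\dots,c_q]$ of $Q$ with $q\geq2$ and no marked internal node.

We claim that for $0<i<q$, some member of $\cS(c_i)$ has $Q[c_i,c_q]$ as a prefix. The suffix of $Q$ from $c_i$ is $Q(c_i\mid Z)$, so it has at most $p$ pieces, all in $\cA_j(Z)\cup\cA_j(c_i)$. Let $L$ consist of the pieces before the first one that belongs to $\cA_j(Z)$, or of all the pieces if there is no such one. Then $L$ ends at a marked node. As $c_i,\dots,c_{q-1}$ are unmarked, $L$ reaches $c_q$. All its pieces are in $\cA_j(c_i)$, so $L\in\cS(c_i)$, and the claim holds.

Choose $L_1\in\cS(c_1)$ with prefix $Q[c_1,c_q]$, and follow the pointers from it, including deleted ones. Suppose that $L_i$ has prefix $Q[c_i,c_q]$ and that $i+1<q$. By the claim, $L_i^-$ shares the prefix $Q[c_{i+1},c_q]$ with some member of $\cS(c_{i+1})$. The element $L_{i+1}$ to which $L_i$ points shares at least as long a prefix with $L_i^-$, so it also begins with $Q[c_{i+1},c_q]$. Hence $L_1,\dots,L_{q-1}$ spell $Q[c_1,c_q]$.

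These elements are distinct, and at most one cycle of pointers is reachable from $L_1$. So the sequence uses at most one deleted pointer, and it consists of at most two upward paths of the forest. Counting its first dart as one more block, the segment is a concatenation of $O(\log^2 n)$ blocks.
\end{proof}

\begin{lemma}
\label{lem:AB}
$(A_j)$ implies $(B_j)$.
\end{lemma}

\begin{proof}
For each path in $\cA_j(u)$ that is a concatenation of at most $b$ blocks, fix one such decomposition. Call the blocks appearing in these decompositions the \emph{blocks of $u$}.

Let $I$ and $J$ be blocks such that $J$ contains the last dart of $I$. Cut $J$ just after that dart, and remove from the two paths their longest common suffix. If $I'$ and $J'$ are the remaining parts, call $I'\circ\rev(J')$ the \emph{turn} from $I$ to $J$. The set $\cB_j(u)$ contains the following paths and their reversals:
\begin{enumerate}
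\item[(i)] every prefix, made of whole blocks, of a decomposed path of $\cA_j(u)$, including that path itself;
\item[(ii)] the turn from $I$ to $J$, if it is a path, for every block $I$ of $u$ and every block $J$ containing the last dart of $I$.
\end{enumerate}
By Lemma~\ref{lem:blocks}(a), $|\cB_j(u)|=\Ot(1)$.

Consider a connector $\Con(x,y\mid Z)$ of order $j$. Let $\alpha=Q(x\mid Z)$ and $\beta=Q(y\mid Z)$, and let $r$ be their first common node. The connector is $\alpha[x,r]\circ\rev(\beta[y,r])$. Split $\alpha$ and $\beta$ into pieces by $(A_j)$. By Lemma~\ref{lem:blocks}(b), each piece has a fixed decomposition into blocks. If $r=\rho$, then paths of type (i) and their reversals suffice.

Otherwise, let $I$ and $J$ be the blocks in the decompositions of $\alpha$ and $\beta$, respectively, that contain their common dart leaving $r$. From $r$ onwards both blocks follow $Q(r\mid Z)$. Since $\cB_j$ is closed under reversal, we may exchange $x$ and $y$ if necessary and assume that $I$ ends no later than $J$. Then $J$ contains the last dart of $I$. The paths $\alpha[x,r]$ and $\beta[y,r]$ share only $r$, so the common suffix removed in the turn from $I$ to $J$ starts exactly at $r$.

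The connector thus consists of the part of $\alpha$ before $I$, the turn from $I$ to $J$, and the reversal of the part of $\beta$ before $J$. The first and last parts consist of $O(1)$ paths of type (i) or their reversals. The turn is of type (ii), because $I$ is a block of a member of $Z+x$.
\end{proof}

For the second implication we move the sources, one at a time, until a single original source can predict all their positions.

\begin{lemma}
\label{lem:BA}
For $j<k$, $(B_j)$ implies $(A_{j+1})$.
\end{lemma}

\begin{proof}
For a node $u$, let $K_0(u)=\{u\}$, and let $K_{i+1}(u)$ consist of $K_i(u)$ and the endpoints of all paths in $\cB_j(K_i(u))$. Put $\ell=(j+1)^2$. As $\ell$ is a constant, $|K_\ell(u)|=\Ot(1)$. Define
\[
\cA_{j+1}(u)=\cB_j(K_\ell(u))\ \cup\ \bigl\{Q(z\mid Z) : Z+z\text{ is a multiset of $j+1$ nodes of }K_\ell(u)\bigr\}.
\]
This set also has $\Ot(1)$ members.

Let $|T|=j+1$ and $x\in T$. We must split $Q(x\mid T-x)$ into $O(1)$ paths from $\cA_{j+1}(T)$. We apply Lemma~\ref{lem:exchange} repeatedly. After $i$ applications we hold a multiset $T_i$ of size $j+1$, a member $x_i\in T_i$, and a nonempty set $S$ of nodes of the original $T$, such that
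\begin{enumerate}
\item[(I1)] every member of $T_i$ lies in $K_i(S)$;
\item[(I2)] $Q(x\mid T-x)$ consists of $O(i)$ paths from $\cB_j(K_i(T))$, followed by $Q(x_i\mid T_i-x_i)$.
\end{enumerate}
Initially $T_0=T$, $x_0=x$, and $S$ contains all the nodes of $T$.

The process runs in phases. A phase fixes some $u\in S$ and sets $S'=S\setminus\{u\}$. A member of $T_i$ is \emph{shared} if it lies in $K_i(u)\cap K_i(S')$. The phase repeatedly performs the first of the following steps that applies.

\emph{Step 1.} If all members of $T_i$ lie in $K_i(u)$, the whole process stops.

\emph{Step 2.} If all members of $T_i$ lie in $K_i(S')$, replace $S$ by $S'$ and begin a new phase. The invariants still hold.

\emph{Step 3.} Otherwise, by (I1), $T_i$ has members $y\in K_i(u)\setminus K_i(S')$ and $y'\in K_i(S')\setminus K_i(u)$. By $(B_j)$, the connector $\Con(y,y'\mid T_i-y-y')$ splits into pieces from $\cB_j(T_i)$. By (I1), each piece has both endpoints in $K_{i+1}(u)$ or both endpoints in $K_{i+1}(S')$.

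List the endpoints of the pieces in order from $y$ to $y'$, and let $c$ be the first one in $K_{i+1}(S')$. It exists because $y'$ qualifies. We have $c\in K_{i+1}(u)$ as well: either $c=y$, or the piece ending at $c$ starts outside $K_{i+1}(S')$. Apply Lemma~\ref{lem:exchange} to $T_i$, $x_i$, $y$, $y'$ and $c$, obtaining $T_{i+1}$ and $x_{i+1}$. Then (I1) holds for $i+1$. The path $P$ of that lemma is trivial, or is a connector of order $j$ all of whose arguments lie in $T_i+c$, and hence in $K_{i+1}(T)$. So $(B_j)$ gives (I2) for $i+1$.

Step 3 replaces a member that is not shared by one that is, and shared members remain shared during the phase. A phase therefore performs Step 3 at most $j+1$ times. There are at most $j+1$ phases, since Step 1 applies as soon as $|S|=1$. So the process stops with $i\le\ell$. At that point $Q(x_i\mid T_i-x_i)\in\cA_{j+1}(u)$, and (I2) gives the required pieces.
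\end{proof}

\paragraph{The lists}
By induction, $(A_j)$ holds for all $j\le k$. Let $\Last_v(v)=\emptyset$. For $x\neq v$, let $\Last_v(x)$ be the set of edges of $G$ entering $v$ whose arc is the last arc of a path in $\cA_j(x^-)\cup\cA_j(x^+)$, for some $j\le k$. Each list has $\Ot(1)$ edges.

Let $s$ and $F$ be as in Thm.~\ref{thm:lists}, and let $P$ and $T=\{x_1,\dots,x_q\}$ be as in Lemma~\ref{lem:flow}. Since $v$ is reachable in $G\setminus F$, the path $P$ uses no spare arc, and it corresponds to a shortest $s$--$v$ path in $G\setminus F$. Its last arc $e$ is used by
\[
\varphi(T)=\sum_{j=1}^{q}Q\bigl(x_j\mid\{x_1,\dots,x_{j-1}\}\bigr).
\]
One of these augmenting paths must therefore traverse $e$ forwards. As $e$ enters $\rho$, it is the last arc of that path, and so also of its last piece. This piece lies in $\cA_j(T)$ for some $j\le k$. Every member of $T$ is $x^-$ or $x^+$ for some $x\in\{s\}\cup V(F)$, so the edge of $e$ is in $\Last_v(\{s\}\cup V(F))$.

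The construction never enumerates fault sets. Each of its $k$ levels handles $\Ot(n)$ paths. It compares them, decomposes a forest, splits paths into the fewest blocks by dynamic programming, and computes minimum-cost flows of value at most $k$ with costs of polynomially many bits. All this takes deterministic polynomial time. The proof of Thm.~\ref{thm:lists} is complete.\qed

\section{Many Failures in Unweighted Graphs}
\label{sec:many}

When the graph is unweighted and only the distance is wanted, the dependence on $f$ can be made linear. The method belongs to the oracle literature. Van den Brand and Saranurak \cite{BS19} read distances under failures from a matrix of generating functions, and Karczmarz and Sankowski \cite{KS23} access matrix powers through the Frobenius normal form. We only observe that this representation divides into labels.

\begin{theorem}
For every $f\geq1$, not necessarily constant, unweighted directed $n$-vertex graphs have $f$-FT distance labels of $O(fn\log n)$ bits.
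\end{theorem}

\begin{proof}
There are at most $n^2(n^2+1)^f$ queries $(s,t,F)$. Choose a prime $q>n^3(n^2+1)^f$ with $\log q=O(f\log n)$, and give every edge a variable. For a query with finite distance, sum over all shortest $s$--$t$ paths in $G\setminus F$ the product of the variables on the path. This is a nonzero polynomial over $\mathbb F_q$ of degree less than $n$. The product of these polynomials over all queries has degree less than $q$, so some assignment in $\mathbb F_q$ makes all of them nonzero. Let $A$ be the adjacency matrix filled with these values.

Write $A=U^{-1}CU$, where $C$ is the Frobenius normal form of $A$. It is block diagonal with companion matrices as blocks, so $O(n)$ field elements describe it. The label of a vertex $x$ holds its name, $C$, row $x$ of $U^{-1}$ and column $x$ of $U$. An edge holds the labels of its endpoints.

Let $X=\{s,t\}\cup V(F)$. From the labels, the decoder computes the $X\times X$ submatrix $M$ of $\sum_{i\ge0}z^iA^i$, modulo $z^n$. Let $B$ be the matrix of generating functions of the nonempty walks between vertices of $X$ that have no internal vertex in $X$. Cutting a walk at its visits to $X$ shows that $M=(I-B)^{-1}$, so the decoder obtains $B=I-M^{-1}$. It erases the linear term of $B_{xy}$ for each failed edge $(x,y)$, and sets the row and column of each failed vertex to zero. Call the result $B'$. The $(s,t)$ entry of $(I-B')^{-1}$ is the generating function of the $s$--$t$ walks in $G\setminus F$. By the choice of $A$, the degree of its lowest nonzero term is $\dist(s,t,G\setminus F)$. The entry is zero if $t$ is unreachable.
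\end{proof}

\end{document}
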